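# A quadratic bound in the Demailly–Siu criterion of very ampleness

Claude

*Autonomous unpublished manuscript*

## Introduction

Throughout, $X$ is a smooth complex projective variety of dimension $n$, $K$ is its canonical bundle, and $L$ is an ample line bundle on it. Fujita [**F1**] conjectured that $K+mL$ is spanned for $m\ge n+1$ and very ample for $m\ge n+2$. This would make $2K+mL$ very ample for $m\ge 2n+3$, which is sharp on $\mathbb P^n$. The bounds for $2K+mL$ in the literature, however, grow at least exponentially with $n$. Here we prove that $m\ge 16n^2$ is enough.

For surfaces both conjectures follow from [**R**]. In any dimension, Angehrn and Siu [**AS**] gave quadratic bounds for spannedness and for the separation of distinct points. For spannedness a linear bound is due to Han [**H**], and the sharp bound is the subject of the recent preprint [**O**]. Tangent vectors are harder, and for $n\ge3$ no bound depending only on $n$ is known for the very ampleness of $K+mL$. Spannedness gives a polynomial bound if one allows about $n$ copies of $K$ (see [**M**; Theorem E]). With two copies, the first bound was $12n^n$ [**D1**]. Siu's method [**S**], as refined by Demailly [**D2**], gives the following criterion:

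*Let $x_1,\dots,x_h$ be distinct points of $X$ and let $s_1,\dots,s_h\ge0$ be integers. If $m\ge 2+\sum_i\binom{3n+2s_i-1}{n}$, then $2K+mL$ generates $(s_i)$-jets at $(x_i)$. In particular it is very ample for $m\ge2+\binom{3n+1}{n}$.*

Here a line bundle $M$ *generates $(s_i)$-jets at $(x_i)$* if $H^0(X,M)\to\bigoplus_i M\otimes\mathcal O_X/\mathfrak m_{x_i}^{s_i+1}$ is surjective.

We will show that the same conclusion holds when
$$m>2e^2\max\Bigl(n^2,\ \sum_i(1+s_i/n)^n\Bigr)+n+1 ,$$
where $e=2.718\dots$. Moreover the coefficient $2$ of $K$ may be replaced by any real number $1+\beta>1$, and the bound for very ampleness is then of order $n^{1+1/\beta}$. Sections are produced by the usual consequence of Nadel's vanishing theorem [**L**; 9.3.2, 9.4.8]:

**Theorem 0.** *Let $M$ be a line bundle and $D$ an effective $\mathbb Q$-divisor such that $M-K-D$ is ample. Suppose that $\operatorname{mult}_{x_i}D\ge n+s_i$ for each $i$ and that $(X,D)$ is klt outside a finite set. Then $M$ generates $(s_i)$-jets at $(x_i)$.*

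Large multiplicities are easy to obtain, and the difficulty is to exclude non-klt centres of positive dimension. By a convexity argument, such a centre yields a valuation which imposes few conditions on sections. We show that every valuation with a centre of positive dimension imposes many. The proof is by descending induction on the dimension of the centre. As in [**S**] and [**D2**], the extra multiple of $K$ allows adjoint sections to be fed back into the construction. No estimate of the multiplicity of a centre is needed.

The counting function and the convexity argument are in §1. In §2 we construct divisors in the adjoint class, and in §3 we use them to carry out the induction. The main theorem is stated and proved in §4.

## §1. Preliminary observations

(1.1) We regard $K$ and $L$ as divisors, and refer to [**L**] for multiplier ideals. The zero set of $\mathcal J(D)$ is denoted by $\operatorname{Nklt}(D)$.

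By a *valuation* we mean $u=\alpha\operatorname{ord}_E$, where $\alpha>0$ is real and $E$ is a prime divisor on a smooth projective birational model $\pi:Y\to X$. Its *centre* is $\pi(E)$, and its log discrepancy is $A(u)=\alpha(1+\operatorname{ord}_EK_{Y/X})$. For a nonzero ideal $\mathfrak b$ and $c>0$ we have
$$u(\mathcal J(\mathfrak b^c))>c\,u(\mathfrak b)-A(u),$$
and similarly for divisors. We also admit the *trivial valuation* $u=0$, with centre $X$ and $A(u)=0$.

An *order function* is a function $v=\min(u_1,\dots,u_h)$, where the $u_i$ are valuations. It is evaluated on effective $\mathbb Q$-divisors and on sections, with the value $+\infty$ on the zero section. We have $v(\psi\psi')\ge v(\psi)+v(\psi')$, and the conditions $v\ge\rho$ and $v>\rho$ define linear subspaces.

(1.2) Let $B$ be an ample $\mathbb Q$-divisor. Only finitely many such $B$ will be considered at a time, and the degree $k$ runs over the positive multiples of a fixed common denominator. Put $R_k=H^0(X,kB)$. For an order function $v$ and a valuation $u$, set
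$$Z_k(B,v)=\int_0^\infty \dim\bigl(R_k/\{\psi\mid v(\psi)>kt\}\bigr)\,e^{-t}\,dt,$$
$$Z(B,v)=\limsup_{k\to\infty}k^{-n}Z_k(B,v),\qquad F(B,u)=A(u)+\log Z(B,u).$$

Thus $Z_k(B,v)=\sum_i e^{-v(\psi_i)/k}$ for a basis $\{\psi_i\}$ of $R_k$ adapted to $v$. Up to normalization, $e^F$ is the asymptotic form of the functional minimized in [**O**]. We will not minimize it, and no result of [**O**] is used.

(1.3) We need three simple properties.

a) *If $B'-B$ is ample or zero, then $Z(B,u)\le Z(B',u)$ for every valuation $u$.*

Indeed, for large $k$ we can multiply by a section of $k(B'-B)$ which does not vanish identically on the centre of $u$.

b) *Let $a\in\mathbb R$. If $v'(\psi)\ge v(\psi)+ka$ for all $k$ and all $\psi\in R_k$, then $Z(B,v')\le e^{-a}Z(B,v)$.*

The integrand in (1.2) is zero for $t<0$, so this follows by translating $t$.

c) *For $v=\min_i\frac n{n+s_i}\operatorname{ord}_{x_i}$ we have $Z(B,v)\le\sum_i(1+s_i/n)^n$.*

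Here the codimension of $\{v>kt\}$ is at most $\sum_i\bigl(kt(1+s_i/n)+n\bigr)^n/n!$.

(1.4) The next lemma turns lower bounds for $F$ into bounds on non-klt loci. The convexity of the function $\xi$ in its proof, and the use of a supporting line, are taken from Fujita [**F2**; (1.2), (2.2)].

**Lemma.** *Let $1\le j\le n$, and suppose that $F(B,u)\ge\Phi$ for every valuation $u$, trivial or not, whose centre has dimension $\ge j$. Let $v$ be an order function and let $t>0$ satisfy $t+\log Z(B,v)<\Phi$. Then there is an effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}B$ with $v(D)\ge t$ and $\dim\operatorname{Nklt}(D)<j$.*

*Proof.* Take $t<t'<t''$ with $t''+\log Z(B,v)<\Phi$. Some nonzero $\psi$ in some $R_k$ has $v(\psi)\ge kt''$. Otherwise (1.3;b), with $v'$ trivial and $a=-t''$, would give $F(B,0)<\Phi$.

Let $\mathfrak b_k$ be the base ideal of $\{\psi\in R_k\mid v(\psi)\ge kt\}$. These ideals form a graded system. Fix a positive integer $p$ with $(1-1/p)t'\ge t$. For $k\ge2$ large and divisible, $\mathfrak j=\mathcal J(\mathfrak b_k^{p/k})$ contains $\mathcal J(\mathfrak b_l^{p/l})$ whenever $\mathfrak b_l\ne0$ [**L**; §11.1]. By subadditivity [**L**; 9.5.20] we have $\mathfrak b_l^p\subset\mathcal J(\mathfrak b_l^p)\subset\mathfrak j^{\,l}$. Hence every nontrivial valuation $u$ satisfies
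$$u(\mathfrak b_l)/l\ \ge\ u(\mathfrak j)/p\ >\ u(\mathfrak b_k)/k-A(u)/p\qquad\text{for all }l.\tag{1}$$

Let $kD$ be a general member of the linear system defining $\mathfrak b_k$. Then $v(D)\ge t$ and $\mathcal J(D)=\mathcal J(\mathfrak b_k^{1/k})$ [**L**; 9.2.26]. Assume that $\dim\operatorname{Nklt}(D)\ge j$. Then there is a nontrivial valuation $u$, with centre of dimension $\ge j$, such that $u(\mathfrak b_k)\ge kA(u)$. For $\tau\ge0$ put
$$\xi(\tau)=\inf\{u(\psi)/l\mid 0\ne\psi\in R_l,\ v(\psi)\ge l\tau\}\in[0,+\infty],$$
the infimum being taken over all $l$.

This function is nondecreasing and is finite on $[0,t'']$. Since $B$ is ample, $\xi(0)=0$. Products of powers of sections give the convexity inequality with rational weights, and monotonicity extends it to real weights. By (1) we have $\xi(t)\ge(1-1/p)A(u)$, so $\xi(t')\ge(t'/t)\xi(t)\ge A(u)$.

A supporting line at $t'$ has a slope $\gamma\ge\xi(t')/t'>0$, and $\xi(\tau)\ge A(u)+\gamma(\tau-t')$ for all $\tau\ge 0$. For the valuation $u'=u/\gamma$, this gives
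$$u'(\psi)\ge v(\psi)+l\,(A(u')-t')\qquad\text{for all }\psi\in R_l .$$
By (1.3;b) we get $F(B,u')\le t'+\log Z(B,v)<\Phi$, contrary to the hypothesis. ∎

## §2. Divisors in the adjoint class

(2.1) This section is devoted to the following

**Lemma.** *Let $B$ be a $\mathbb Q$-divisor and let $D\sim_{\mathbb Q}B$ be effective. Let $u$ be a nontrivial valuation with $u(D)\ge A(u)+\kappa$, where $\kappa>0$, and let $c>n+1$ be rational. Then, for any finite set of points off $\operatorname{Nklt}(D)$, there is an effective $\mathbb Q$-divisor $G\sim_{\mathbb Q}K+B+cL$ with $u(G)\ge\kappa$ which passes through none of them.*

The proof combines Kollár's use of Hilbert polynomials [**Kol**] with the device of lowering a minimal twist, as in Popa–Schnell [**PS**].

(2.2) Put $U=X-\operatorname{Nklt}(D)$. The centre $W$ of $u$ is disjoint from $U$. For $a\in\mathbb Q$, let $\mathcal G(a)$ be the set of effective $G\sim_{\mathbb Q}K+B+aL$ with $u(G)\ge\kappa$. Let $\Sigma(a)$ be the set of points of $U$ lying on every member of $\mathcal G(a)$. It is closed in $U$ and decreases as $a$ increases. It is empty for large $a$, since a given power of the ideal of $W$ becomes spanned after twisting by a large multiple of $L$.

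It is enough to show $\Sigma(c)=\emptyset$. Indeed, suitable multiples of finitely many members of $\mathcal G(c)$ span a linear system, and a general member of it avoids every point which one of them avoids.

So let $a_0=\inf\{a\mid\Sigma(a)=\emptyset\}$ and assume $a_0>n+1$. By the Noetherian property, there is a rational $a_1<a_0$ such that $\Sigma(a)=\Sigma(a_1)\neq\emptyset$ for $a_1\le a<a_0$. Let $V$ be the closure in $X$ of an irreducible component of $\Sigma(a_1)$. Then $V$ lies on every member of $\mathcal G(a)$ for every $a<a_0$.

If $V\ne X$, suitable multiples of finitely many members of $\mathcal G(a_1)$ span a subsystem of some $|p(K+B+a_1L)|$ whose base ideal $\mathfrak c$ has the following properties: $u(\mathfrak c)\ge p\kappa$, and $V$ is an irreducible component of the zero set of $\mathfrak c$. If $V=X$, put $p=0$.

Choose an integer $N>np+1$ such that $NB$ is integral. Since $a_0>n+1$, there is a rational $a_2>a_0$ with
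$$(N-1)a_2+n+1<Na_0 .$$
Choose $G'\in\mathcal G(a_2)$ with $V\not\subset\operatorname{Supp}G'$. Let $q_0$ be the least integer $>(N-1)a_2$, and put $M_q=N(K+B)+qL$. We will prove:

$(*)$ *For some integer $q$ with $q_0\le q\le q_0+n$, there is $\psi\in H^0(X,M_q)$ with $u(\psi)\ge N\kappa$ and $\psi|_V\ne0$.*

Then $\frac1N\operatorname{div}\psi\in\mathcal G(q/N)$ and $q/N<a_0$, which is the desired contradiction.

(2.3) Suppose first that $V=X$, and put $\Theta=D+(N-1)G'$. Then
$$M_q-K-\Theta\sim_{\mathbb Q}(q-(N-1)a_2)L.$$
By Nadel's theorem, $h^0(M_q\otimes\mathcal J(\Theta))$ is a polynomial in $q$ of degree $n$ for $q\ge q_0$. It is therefore nonzero for one of the $n+1$ values in $(*)$. A section $\psi$ of this sheaf has $u(\psi)>u(\Theta)-A(u)\ge N\kappa$, as required.

(2.4) Suppose next that $V\ne X$. Take a projective log resolution $\pi:Y\to X$ of $D$, $G'$ and $\mathfrak c$ on which the divisor of $u$ appears, and write $\mathfrak c\mathcal O_Y=\mathcal O_Y(-C)$. Let $\sum E_i$ be a simple normal crossing divisor which contains the exceptional divisors and supports $\pi^*D$, $\pi^*G'$ and $C$.

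Choose $\Delta=\sum\delta_iE_i$, with small positive rational coefficients, such that $(q_0-(N-1)a_2)\pi^*L-\Delta$ is ample. For rational $\gamma\in[0,n]$ put
$$\Theta_\gamma=\pi^*\bigl(D+(N-1-p\gamma)G'\bigr)+\gamma C+\Delta-K_{Y/X}=\sum_i\theta_i(\gamma)E_i .$$
Then $\pi^*M_q-K_Y-\Theta_\gamma$ is $\mathbb Q$-linearly equivalent to
$$\gamma\bigl(p\,\pi^*(K+B+a_1L)-C\bigr)+\bigl(q-(N-1)a_2+p\gamma(a_2-a_1)\bigr)\pi^*L-\Delta .$$
The first term is nef, so the sum is ample for $q\ge q_0$.

Consider the indices $i$ with $\pi(E_i)\supset V$. For these, $E_i$ does not occur in $\pi^*G'$, and it occurs in $C$ only if $\pi(E_i)=V$. Since $V$ meets $U$ and $\Delta$ is small, they satisfy $\theta_i(0)<1$. One of them satisfies $\theta_i(n)\ge1$, because the log canonical threshold of $\mathfrak c$ at the generic point of $V$ is at most $n$.

Fix the least $\gamma$ for which one of these $\theta_i(\gamma)$ equals $1$. For a general choice of the $\delta_i$ the index is unique; call it $0$. Then $\pi(E_0)=V$. Put
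$$\Xi=\lfloor\Theta_\gamma\rfloor-E_0,\qquad \tilde M_q=\pi^*M_q-\Xi .$$

Apply the Kawamata–Viehweg vanishing theorem on $Y$ and on $E_0$. For $q\ge q_0$, it shows that $H^0(Y,\tilde M_q)\to H^0(E_0,\tilde M_q)$ is surjective and that $h^0(E_0,\tilde M_q)$ is a polynomial in $q$ of degree $\le n$. This polynomial is not zero. Indeed, no component with positive coefficient in $\Xi$ has an image containing $V$. So, for large $q$, some section of $M_q$ vanishes to high order along these images without vanishing identically on $V$.

Hence, for one of the values of $q$ in $(*)$, there is a section of $\tilde M_q$ which is nonzero on $E_0$. The negative part of $\Xi$ is exceptional, so this section comes from some $\psi\in H^0(X,M_q)$ with $\operatorname{div}\pi^*\psi\ge\Xi$ and $\operatorname{ord}_{E_0}\psi=0$. Thus $\psi|_V\ne0$.

Finally write $u=\alpha\operatorname{ord}_{E_1}$. We have $E_1\ne E_0$ since $W\cap U=\emptyset$. Therefore
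$$u(\psi)>\alpha(\theta_1(\gamma)-1)\ge u(D)+(N-1-p\gamma)\kappa+\gamma p\kappa-A(u)\ge N\kappa .$$
This proves $(*)$ and the lemma. ∎

## §3. The estimate along a centre

(3.1) We first bound $F$ from below when the centre is cut out by divisors of prescribed orders.

**Lemma.** *Let $u$ be a nontrivial valuation with centre $W$ of dimension $d\ge1$, and put $r=n-d$. Let $H$ be an ample $\mathbb Q$-divisor and let $\lambda>0$. Suppose that $G_1,\dots,G_r\sim_{\mathbb Q}H$ are effective, that $u(G_i)\ge i\lambda$ for each $i$, and that $W$ is an irreducible component of $\bigcap_i\operatorname{Supp}G_i$. Then, for any positive rational numbers $\beta$ and $\mu$,*
$$F(\beta H+\mu L,u)\ \ge\ r\bigl(1+\log(1-e^{-\lambda\beta})\bigr)+\log\frac{\mu^d}{d!}.$$

The proof occupies (3.2)–(3.5). Put $B=\beta H+\mu L$. Take a positive integer $p$ such that $pH$ is integral and spanned, and $pG_i=\operatorname{div}\sigma_i$ with $\sigma_i\in H^0(X,pH)$. Choose $\sigma_0\in H^0(X,pH)$ not vanishing identically on $W$. We consider only large degrees $k$ for which $l=\beta k/p$ and $\mu k$ are integers.

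Let $\mathcal O$ be the local ring of $X$ at the generic point of $W$. We regard sections as elements of $\mathcal O$, using $\sigma_0$ and a local generator of $L$ as frames.

(3.2) Put $\mathfrak a_\rho=\{f\in\mathcal O\mid u(f)>\rho\}$. This ideal is $\mathcal O$ for $\rho<0$. For $\rho\ge0$ its colength is finite and grows at most polynomially in $\rho$. For ideals $J\subset I$ of $\mathcal O$, set
$$\ell_\rho(I,J)=\operatorname{length}\frac{I+\mathfrak a_\rho}{J+\mathfrak a_\rho},\qquad P(I,J)=\int_0^\infty\ell_{kt}(I,J)\,e^{-t}\,dt .$$
Both are additive along chains of ideals.

If $u(\sigma)\ge a\ge0$, multiplication by $\sigma$ maps $(I+\mathfrak a_{\rho-a})/(J+\mathfrak a_{\rho-a})$ onto $(\sigma I+J+\mathfrak a_\rho)/(J+\mathfrak a_\rho)$. Hence
$$P(\sigma I+J,J)\le e^{-a/k}P(I,J).\tag{2}$$

By de Fernex–Ein–Mustață [**dFEM**; Theorem 1.1], every proper ideal $\mathfrak a\subset\mathcal O$ of finite colength satisfies
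$$\operatorname{length}(\mathcal O/\mathfrak a)\ge \frac{r^r}{r!\,\operatorname{lct}(\mathfrak a)^r}.$$
We have $\operatorname{lct}(\mathfrak a_\rho)\le A(u)/\rho$ for $\rho>0$. Integrating, and using $x\le e^{x-1}$ for $x=A(u)/r$, we obtain
$$P(\mathcal O,0)\ge\bigl(rk/A(u)\bigr)^r\ge e^{\,r-A(u)}k^r.\tag{3}$$

(3.3) We define ideals $J_b\subset I_b$ for $b\in\mathbb Z_{\ge0}^i$, $0\le i\le r$, by induction on $i$. Start with $I_\emptyset=\mathcal O$ and $J_\emptyset=0$. For $b$ of length $i-1$ and $y\ge0$, put
$$I_{b,y}=\sigma_i^{\,y}I_b+J_b,\qquad J_{b,y}=\sigma_i^{\,y+1}I_b+J_b .$$
For $b,b'$ of length $r$, with $\sigma^b=\sigma_1^{b_1}\cdots\sigma_r^{b_r}$, the following are immediate:

1) $I_b=\sigma^b\mathcal O+J_b$.

2) $(\sigma_1,\dots,\sigma_r)I_b\subset J_b$.

3) $I_{b'}\subset J_b$ if $b<b'$ in the lexicographic order.

Write $P_b=P(I_b,J_b)$ and $q_i=e^{-ip\lambda/k}$. Since $u(\sigma_i)\ge ip\lambda$, additivity and (2) give
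$$\sum_{y=0}^zP_{b,y}\ge(1-q_i^{\,z+1})P_b\tag{4}$$
for every $b$ of length $i-1$ and every integer $z\ge0$.

(3.4) Next we count sections. By hypothesis, $(\sigma_1,\dots,\sigma_r)$ has finite colength in $\mathcal O$. Choose a composition series
$$\mathcal O=\mathfrak c_0\supset\mathfrak c_1\supset\dots\supset\mathfrak c_g=(\sigma_1,\dots,\sigma_r).$$
Since $L$ is ample, for some $k_1$ independent of $k$ there are sections $f_\nu\in H^0(X,k_1L)$ with $f_\nu\in\mathfrak c_{\nu-1}-\mathfrak c_\nu$. Let $w_k$ be the rank of the restriction of $H^0(X,(\mu k-k_1)L)$ to $W$. Then
$$\lim_{k\to\infty} k^{-d}w_k=(L^d\cdot W)\,\mu^d/d!\ \ge\ \mu^d/d!.\tag{5}$$

Fix $\rho\ge0$, and let $b$ have length $r$ and $|b|=\sum b_i\le l$. By (3.3), the module $(I_b+\mathfrak a_\rho)/(J_b+\mathfrak a_\rho)$ is a quotient of $\mathcal O/\mathfrak c_g$ via $1\mapsto\sigma^b$. The images of the $\mathfrak c_\nu$ filter it with exactly $\ell_\rho(I_b,J_b)$ nonzero steps. Each such step is a one-dimensional space over the function field of $W$, generated by the corresponding $\sigma^bf_\nu$. In that step, the sections
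$$\sigma_0^{\,l-|b|}\sigma^bf_\nu\,\varphi\in R_k,\qquad\varphi\in H^0(X,(\mu k-k_1)L),$$
span a $\mathbb C$-subspace of dimension $w_k$.

By (3.3;3), all these steps, for the various $b$, are distinct steps of a single filtration of $\mathcal O/\mathfrak a_\rho$. So the image of $R_k$ in $\mathcal O/\mathfrak a_\rho$ has dimension at least $w_k\sum_{|b|\le l}\ell_\rho(I_b,J_b)$. Integrating, we get
$$Z_k(B,u)\ge w_k\sum_{|b|\le l}P_b ,\tag{6}$$
where $b$ runs over indices of length $r$.

(3.5) To estimate this sum, take independent random variables $T_1,\dots,T_r$ with $\Pr(T_i\ge x)=e^{-x}$ for $x\geq0$. Put $Y_i=\lfloor kT_i/(ip\lambda)\rfloor$, so that $\Pr(Y_i\le z)=1-q_i^{\,z+1}$. For $b$ of length $i$, set
$$\phi(b)=\Pr\bigl(|b|+Y_{i+1}+\dots+Y_r\le l\bigr).$$

For $b$ of length $i-1$, the number $\phi(b,y)$ is nonincreasing in $y$ and vanishes for large $y$. By partial summation and (4),
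$$\sum_y\phi(b,y)P_{b,y}\ \ge\ \sum_z\bigl(\phi(b,z)-\phi(b,z+1)\bigr)\Pr(Y_i\le z)\,P_b\ =\ \phi(b)P_b .$$
Applying this for $i=r,\dots,1$, we find
$$\sum_{|b|\le l}P_b\ \ge\ \Pr\Bigl(\sum_iY_i\le l\Bigr)P_\emptyset\ \ge\ \Pr\Bigl(\sum_i T_i/i\le\lambda\beta\Bigr)P_\emptyset\ =\ (1-e^{-\lambda\beta})^rP_\emptyset .$$
The last equality is the classical fact that $\sum T_i/i$ has the law of $\max T_i$. It follows by induction on $r$ from
$$\int_0^x re^{-ry}(1-e^{-(x-y)})^{r-1}dy=(1-e^{-x})^r.$$

Together with (3), (5) and (6), this yields
$$Z(B,u)\ge\frac{\mu^d}{d!}\,(1-e^{-\lambda\beta})^r\,e^{\,r-A(u)},$$
which is the assertion of (3.1). ∎

(3.6) Now we come to the induction. Consider real numbers $\lambda>0$, $\mu>0$, $\beta_1\ge\dots\ge\beta_{n-1}>\beta_n=0$ and $\Phi_1,\dots,\Phi_n$. We call these data *admissible* if

i) $\Phi_j-\Phi_{j-1}\ge\lambda(1+\beta_j)$ for $2\le j\le n$, and

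ii) $\Phi_d\le(n-d)\bigl(1+\log(1-e^{-\lambda\beta_d})\bigr)+\log(\mu^d/d!)$ for $1\le d\le n$.

For $d=n$, the first term on the right of ii) is read as $0$.

**Proposition.** *Take admissible data with $\mu$ and all $\beta_d$ rational, and a rational number $c>n+1$. Put*
$$H=K+(\mu+c)L,\qquad B_d=\beta_dH+\mu L .$$
*Then, for $1\le d\le n$, we have $F(B_d,u)\ge\Phi_d$ for every valuation $u$ whose centre has dimension $\ge d$.*

*Proof.* By Mori's theory $K+(n+1)L$ is nef (see [**F1**]), so $H$ and the $B_d$ are ample. For $j>d$, the difference $B_d-B_j$ is ample or zero. Note also that
$$K+B_j+cL=(1+\beta_j)H .$$

We use descending induction on $d$. For $d=n$ the valuation is trivial and $Z(B_n,0)=\mu^nL^n/n!$, so ii) gives the assertion.

Let $d<n$. If the centre of $u$ has dimension $>d$, then $F(B_d,u)\ge F(B_{d+1},u)\ge\Phi_{d+1}>\Phi_d$ by (1.3;a). So let the centre $W$ have dimension $d$, put $r=n-d$, and assume that $F(B_d,u)<\Phi_d$.

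For $d<j\le n$ put $\kappa_j=\Phi_j-\Phi_d$. By (1.3;a),
$$A(u)+\kappa_j+\log Z(B_j,u)\le F(B_d,u)+\kappa_j<\Phi_j .$$
By the induction hypothesis, we can apply (1.4) to $B_j$ with $v=u$ and $t=A(u)+\kappa_j$. We get an effective $D_j\sim_{\mathbb Q}B_j$ with $u(D_j)\ge A(u)+\kappa_j$ and $\dim\operatorname{Nklt}(D_j)<j$.

By i) and the monotonicity of the $\beta_j$, we have $\kappa_j\ge(j-d)\lambda(1+\beta_j)$. Apply (2.1) to $D_j$ and divide by $1+\beta_j$. This gives effective divisors $G\sim_{\mathbb Q}H$ with $u(G)\ge(j-d)\lambda$, avoiding any prescribed finite set off $\operatorname{Nklt}(D_j)$. In particular, given finitely many subvarieties of dimension $j$, we can choose $G$ to contain none of them.

Now choose $G_r,G_{r-1},\dots,G_1$ in this order, using $j=d+i$ for $G_i$. Put $X_r=X$ and $X_{i-1}=X_i\cap\operatorname{Supp}G_i$. We take $G_i$ so that it contains no $(d+i)$-dimensional component of $X_i$. Then $\dim X_i\le d+i$ for all $i$. Each $G_i$ contains $W$, since $u(G_i)\ge i\lambda>0$. Hence $W$ is an irreducible component of $X_0$.

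Thus (3.1) applies, and together with ii) it gives $F(B_d,u)\ge\Phi_d$. This contradicts the assumption. ∎

## §4. Main results and remarks

(4.1) Fix distinct points $x_1,\dots,x_h$ and integers $s_i\ge0$, and put $S=\sum_i(1+s_i/n)^n$. The preceding sections give the following criterion.

*Take admissible data with $n+\log S<\Phi_1$. Let $\beta\ge\beta_1$ and $m>(1+\beta)\mu+\beta(n+1)$ be real numbers, and let $M$ be a line bundle such that $M-(1+\beta)K-mL$ is nef. Then $M$ generates $(s_i)$-jets at $(x_i)$.*

To see this, increase $\mu$ slightly to a rational number, and choose a rational $c>n+1$, so that $m>(1+\beta)\mu+\beta c$. The inequalities (3.6;ii) are now strict. Hence we may decrease $\beta_1,\dots,\beta_{n-1}$ slightly to rational numbers and keep the data admissible.

By (3.6) and (1.3;c), Lemma (1.4) applies to $B_1$ with $j=1$, $v=\min_i\frac n{n+s_i}\operatorname{ord}_{x_i}$ and $t=n$. It gives an effective $D\sim_{\mathbb Q}B_1$ such that $\operatorname{mult}_{x_i}D\ge n+s_i$ and $\operatorname{Nklt}(D)$ is finite. Moreover
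$$M-K-B_1=\bigl(M-(1+\beta)K-mL\bigr)+(\beta-\beta_1)H+\bigl(m-(1+\beta)\mu-\beta c\bigr)L$$
is ample. So Theorem 0 applies.

(4.2) **Theorem.** *Let $L$ be an ample line bundle on a smooth complex projective $n$-fold $X$. Let $x_1,\dots,x_h$ be distinct points and $s_1,\dots,s_h\ge0$ integers. Let $\beta>0$ and $m$ be real numbers with*
$$m>e^2(1+\beta)\max\Bigl(n^{1+1/\beta},\ \sum_i(1+s_i/n)^n\Bigr)+\beta(n+1).$$
*Then every line bundle $M$ such that $M-(1+\beta)K-mL$ is nef generates $(s_i)$-jets at $(x_i)$.*

*Proof.* Choose $\Lambda$ such that $n\Lambda$ is larger than the above maximum and $m>e^2(1+\beta)n\Lambda+\beta(n+1)$. Then $\Lambda>n^{1/\beta}\ge1$. Put
$$\lambda=\log\Lambda,\qquad\mu=e^2n\Lambda,\qquad\beta_d=\frac1\lambda\log\frac nd,\qquad\Phi_d=n+\log\frac{(n\Lambda)^d}{d!}.$$

We have $\Phi_j-\Phi_{j-1}=\log(n\Lambda/j)=\lambda(1+\beta_j)$, which is (3.6;i). Next, $e^{-\lambda\beta_d}=d/n$ and $(n-d)\log(1-d/n)\ge-d$. So the right side of (3.6;ii) is at least
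$$n-2d+\log(\mu^d/d!)=\Phi_d .$$
Thus the data are admissible. Finally $\beta_1<\beta$ and $\Phi_1=n+\log(n\Lambda)>n+\log S$, so (4.1) applies. ∎

(4.3) **Corollary.** *Let $P$ be a nef line bundle.*

1) *$2K+mL+P$ is very ample for every integer $m\ge16n^2$.*

2) *If $n\ge3$ and $N\ge2$ is an integer, then $NK+mL+P$ is very ample for every integer $m>e^2N\,n^{N/(N-1)}+(N-1)(n+1)$.*

*Proof.* We must separate two points, for which $S=2$, and generate $1$-jets at one point, for which $S=(1+1/n)^n<e$. For 2), apply (4.2) with $\beta=N-1$. For 1), the case $n=1$ is classical. For $n\ge2$, take $\beta=1$ and note that $n^2>e$ and $2e^2n^2+n+1<16n^2$. ∎

(4.4) Other admissible data give somewhat better numbers. We record two cases, both with $\beta=1$.

For $n=3$, take $e^\lambda=5/2$, $\beta_1=\beta_2=1$, $\mu=19.2$ and
$$(e^{\Phi_1},e^{\Phi_2},e^{\Phi_3})=(48,300,750).$$
Then (3.6;i) holds with equality. The inequalities (3.6;ii) read $48\le(3e/5)^2\mu$, $300\le(3e/5)\mu^2/2$ and $750\le\mu^3/6$, and all three hold. Also $e^3(4/3)^3<48$. By (4.1), *$2K+mL$ is very ample on every smooth threefold for $m\ge43$.* The bound of [**D2**] is $122$.

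For large $n$, put $a=\log n$ and $\Lambda=(n+a)/(1+a)$, and take
$$\lambda=\log\Lambda,\quad\mu=e^2(n+a)\Lambda,\quad\beta_d=\frac1\lambda\log\frac{n+a}{d+a},\quad\Phi_d=n-a+\log\frac{((n+a)\Lambda)^d}{d!}.$$
Admissibility is checked as in (4.2), using $(n-d)\log\frac{n-d}{n+a}\ge-(d+a)$. We have $\beta_1=1$, and $\Phi_1-n=\log\frac{(n+a)^2}{n(1+a)}>1$ for large $n$. Hence, for large $n$, *$2K+mL$ is very ample as soon as*
$$m>\frac{2e^2(n+\log n)^2}{1+\log n}+n+1 .$$
This bound is $O(n^2/\log n)$.

(4.5) Since $(1+s/n)^n\le e^s$, the theorem shows that $2K+mL$ generates $s$-jets at every point when $m>2e^2\max(n^2,e^s)+n+1$. So, for $m\ge16n^2$, one obtains jets of order $\log m-O(1)$, with a constant independent of the dimension.

Our method does not reach the linear bound $2n+3$ predicted for $2K+mL$. It also gives nothing at $\beta=0$, which is the case of Fujita's very ampleness conjecture. The divisors of §2 carry a copy of $K$, so they can enter the count of §3 only if the polarization contains a positive multiple of $K$.
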